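# Quantitative strong equidistribution and the sharp Bogomolov bound on semiabelian varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kühne proved that strict sequences of small points on a semiabelian variety equidistribute. We give a rate of convergence at every archimedean place, with no exceptional set of points. The exponent of the height is optimal for Hölder test functions of exponent at most 1/2, and for all Hölder exponents on abelian varieties. The main step is an optimal lower bound for the essential minimum of a subvariety, with a constant depending only on the dimension of the group. It contains the bounds conjectured by Amoroso–David for tori and by David–Philippon for a fixed abelian variety.

## 1. Introduction

Let $G$ be a semiabelian variety over $\overline{\mathbb Q}$ of dimension $n=g+t\ge1$. It is an extension $\pi:G\to A$ of a $g$-dimensional abelian variety by $\mathbb G_m^t$, given by classes $Q_1,\dots,Q_t\in\operatorname{Pic}^0(A)$. Let $\overline G$ be its standard compactification, a $(\mathbb P^1)^t$-bundle over $A$, and let $M$ be the boundary divisor. Fix an ample symmetric line bundle $N$ on $A$, and denote its pullback by the same letter. Then $M$ and $N$ are nef and $M+N$ is ample. Degrees of subvarieties refer to a fixed very ample multiple of $M+N$.

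The canonical heights $h_M$ and $h_N$ are nonnegative on $G(\overline{\mathbb Q})$. Put
$$H=h_M+h_N^{1/2}.$$
Then $H(mx)=|m|H(x)$, and a sequence is small in Kühne's sense exactly when $H\to0$.

A *proper coset* is a translate of a connected algebraic subgroup other than $G$. An irreducible subvariety is *transverse* if it lies in no proper coset.

### New results

Let $K\subset\overline{\mathbb Q}\subset\mathbb C$ be a number field over which these data are defined. Let $\mu$ be the Haar probability measure on the maximal compact subgroup $G_1$ of $G(\mathbb C)$, and fix an invariant Riemannian distance on $G(\mathbb C)$. For $x\in G(\overline{\mathbb Q})$, let $\mu_x$ be the uniform probability measure on the $K$-conjugates of $x$. Define
$$D(x)=\min_{Y\ni x}\ \deg\big(\text{union of the $K$-conjugates of }Y\big),$$
where $Y$ runs over the proper cosets containing $x$.

**Theorem 1.** *Put $\sigma_0=1$ if $t=0$, and $\sigma_0=1/2$ otherwise. There are $c,C>0$, depending only on the data above, with the following property. Let $H(x)\le1$ and put $\varepsilon=H(x)+D(x)^{-c}$. If $0<\sigma\le1$ and $f:G(\mathbb C)\to\mathbb R$ satisfies $|f(y)-f(y')|\le \operatorname{dist}(y,y')^\sigma$, then*
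$$|\mu_x(f)-\mu(f)|\le C\,\varepsilon^{\min(\sigma,\sigma_0)}\big(\log(2+1/\varepsilon)\big)^{3/2}.$$

In §8 we show that $D(x_i)\to\infty$ along every strict small sequence, so Theorem 1 implies Kühne's theorem at archimedean places. We also show that the exponent of $H(x)$ is optimal for every $G$ when $\sigma\le\sigma_0$. We do not treat rates at finite places, and we do not optimize $c$.

For the second theorem, choose $q_j\in A(\overline{\mathbb Q})$ mapping to $Q_j$ under the polarization $\phi_N$. Put $\gamma=\max_jh_N(q_j)^{1/2}$, with $\gamma=0$ if $t=0$. Thus $\gamma=0$ exactly when $G$ is isogenous to $\mathbb G_m^t\times A$.

**Theorem 2.** *There is $c(n)>0$, depending only on $n$, with the following property. Let $X\subset G$ be transverse and contained in an effective divisor $Z$ on $\overline G$. Let $a,b>0$ be real numbers such that $aM+bN-Z$ is nef. Then the points $x\in X(\overline{\mathbb Q})$ with*
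$$a\big(h_M(x)+\gamma\,h_N(x)^{1/2}\big)+b\,h_N(x)\le c(n)$$
*are not Zariski dense in $X$.*

Write $\operatorname{ess}(X)$ for the essential minimum of the height on $X$. Theorem 2 has two notable special cases.

* If a transverse $X\subset\mathbb G_m^t$ lies on a hypersurface of degree $\omega$, then $\operatorname{ess}(X)\gg_t1/\omega$ for the Weil height.
* If a transverse $X\subset A$ lies on a hypersurface $Z$, then $\operatorname{ess}(X)\gg_g N^g/(Z\cdot N^{g-1})$ for $h_N$. Here we take $b=g\,Z\cdot N^{g-1}/N^g$, the sum of the nonnegative eigenvalues of $Z$ relative to $N$.

Pulling back by $[m]$ shows that both orders of magnitude are optimal.

### Previous results

Kühne's theorem [K] is qualitative. So are its extensions by Ballaÿ–Sombra [BS] to certain logarithmic test functions and by Xue [X] to other metrics.

Rates were known on $\mathbb G_m$ [FRL] and on elliptic curves [BP]. On tori, D'Andrea–Narváez-Clauss–Sombra [DNS] and Carneiro–Das [CD] obtained rates under Fourier-analytic conditions on $f$, with a better dependence on the degree than ours. Our $D(x)$ is modelled on the generalized degree of [DNS].

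On abelian varieties, Yap [Y] proved the bound $O_f(h_N(x)/\eta+\eta)$ for smooth $f$ and for $x$ outside a hypersurface of degree $O(\eta^{-8})$ depending on $f$ and $\eta$. Theorem 1 removes this unknown hypersurface and covers all semiabelian varieties.

For the essential minimum, Amoroso–David [AD] conjectured the toric bound above and proved it up to a power of $\log\omega$. Amoroso–Viada [AV] lowered that power. On abelian varieties, David–Philippon proved a bound polynomial in the degree [DP2] and conjectured the optimal one [DP3]. Galateau [G] proved it up to an arbitrarily small loss in the exponent, assuming a positive density of ordinary primes. Theorem 2 has neither a loss nor a reduction hypothesis.

The uniform height gaps of [GGK, Hu, HLY, LLY] are complementary. They grow with the height of the ambient variety, which ours does not, but leave the dependence on $\deg X$ unspecified.

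### Method

We reduce Theorem 2 to curves. The variational principle of [SUZ] and the arithmetic Hodge index theorem show that the curvature measures on a curve of small height are nearly proportional. The Hodge index theorem was used for Bogomolov-type bounds in [Z1], and on products of curves in [Z2, W]. Stokes' formula converts near-proportionality into near-invariance under translations. A heat flow, with speeds adapted to the degrees of the curve, then gives equidistribution at a scale too fine for the curve to lie on $Z$.

## 2. Preliminaries

We use adelic line bundles as in [Z1]. Intersection numbers are divided by the degree of the ground field, and "semipositive" means semipositive at every place. We normalize $dd^c\log|z|=\delta_0$. For a family $\varphi$ of functions at the archimedean places, $\overline{\mathcal O}(\varphi)$ is the trivial bundle with $\|1\|=e^{-\varphi}$.

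We use four known results.

**(A1)** [Z1, Theorems 1.8 and 1.10]. Let $\overline L$ be semipositive, with $L$ ample, on a projective variety of dimension $d$. Let $e_1$ be the essential minimum of its height and $e_0$ the infimum. Then
$$e_1+de_0\le \overline L^{d+1}/L^d\le(d+1)e_1 .$$
If $e_0>0$, every large power of $L$ has a basis of sections of norm at most $1$ at all places.

**(A2)** [Au, Proposition 3.3.3]. On a curve, the inequality $\overline L^2\le2e_1\deg L$ remains true after adding $\overline{\mathcal O}(\varphi)$ to $\overline L$, for arbitrary smooth $\varphi$. The adelic case follows from the case of models by uniform approximation.

**(A3)** [YZ, Theorem 1.3]. On a smooth projective surface, let $\overline L$ be nef with $L$ big, and let $\overline D$ be integrable with $L\cdot D=0$. Then $\overline L\cdot\overline D^2\le0$.

**(A4)** [CL, §3]; see also [K]. At each place $v$, the canonical metrics on the $Q_j$ define homomorphisms $\ell_{j,v}:G(\mathbb C_v)\to\mathbb R$ extending $\log|x_j|_v$ on the torus. The adelic divisors with Green functions $\max(\pm\ell_{j,v},0)$ are semipositive. Their difference is $\pm\pi^*\overline Q_j$, which has zero curvature, and the sum of all of them is $\overline M$.

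Statement (A4) also applies to the pushout of $G$ by any character $\chi\in\mathbb Z^t$, with $\ell_\chi=\sum\chi_j\ell_j$. The inequalities in (A1)–(A3) extend by continuity to the real combinations of line bundles used below.

**Coordinates.** Fix an archimedean place. Choose linear coordinates $z_1,\dots,z_g$ on $\operatorname{Lie}A$ with $c_1(\overline N)=\frac i2\sum dz_j\wedge d\bar z_j$. Let $w_j=\ell_j+i\theta_j$ be the complex linear form on $\operatorname{Lie}G$ with real part $\ell_j$. Then $(z,w)$ are coordinates on $\operatorname{Lie}G$, and
$$G_1=\{\ell=0\},\qquad G(\mathbb C)=G_1\times\mathbb R_{>0}^t .$$
Let $p:G(\mathbb C)\to G_1$ be the projection.

A subvariety $X$ is transverse if and only if no nonzero invariant holomorphic $1$-form vanishes on it. Indeed, if $X$ is transverse, the sum map $X^m\to G$ is dominant for large $m$. If $X$ lies in a coset of $B$, the forms coming from $G/B$ vanish on it.

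In §§3–5, implied constants depend only on $n$. Statements about the torus or about $A$ are to be omitted if that part is trivial.

## 3. Curvature measures on a curve

In §§3–4 we fix a transverse curve in $G$. Let $\Gamma$ be its smooth projective model and $\Gamma^\circ\subset\Gamma$ the preimage of $G$. Assume that $\Gamma^\circ$ contains infinitely many distinct points $x_i$ with
$$h_M(x_i)\le\alpha,\qquad h_N(x_i)\le\beta,$$
where $\alpha,\beta>0$ and $\gamma\sqrt\beta\le\alpha$.

Work over a totally imaginary number field over which $G$, $N$, $\Gamma$, the points of $\Gamma\setminus\Gamma^\circ$ and $\operatorname{End}A$ are defined. Let $\mathbb E$ denote the mean over its archimedean places $v$. After passing to a subsequence, the Galois orbits of the $x_i$ converge at each $v$ to a probability measure $\nu_v$ on $\Gamma_v(\mathbb C)$. We usually omit $v$.

All local terms of $h_M$ are nonnegative, so
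$$\mathbb E\,\nu(|\ell|)\ll\alpha. \tag{1}$$
In particular $\nu$ is carried by $\Gamma^\circ$.

A *test function of energy at most $E$* is a family $\varphi=(\varphi_v)$ of smooth, real, compactly supported functions on $\Gamma^\circ_v(\mathbb C)$ with $\int d\varphi_v\wedge d^c\varphi_v\le E$ for all $v$.

Let $\overline B$ be semipositive on $\Gamma$, with $\deg B>0$ and $h_{\overline B}(x_i)\le h$. Then
$$\mathbb E\,\Big|\int\varphi\,c_1(\overline B)-\deg B\cdot\nu(\varphi)\Big|^2\le\big(2h\deg B-\overline B^2\big)E. \tag{2}$$
To see this, let $\Delta_v$ be the difference inside the absolute value. For real $u_v$, apply (A2) to $\overline B+\overline{\mathcal O}((u_v\varphi_v)_v)$. This gives $\mathbb E(2u\Delta-u^2E)\le2h\deg B-\overline B^2$. Now take $u=\Delta/E$.

**Toric degrees.** Near $P\in\Gamma\setminus\Gamma^\circ$, with local parameter $\zeta$, we have $\ell=-u_P\log|\zeta|+\text{harmonic}$. The vector $u_P\in\mathbb Z^t$ is independent of $v$. Put
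$$m(\chi)=\sum_P|\chi\cdot u_P|\qquad(\chi\in\mathbb R^t).$$
If $m(\chi)=0$, then $\ell_\chi$ is harmonic on $\Gamma$ and hence constant. Transversality then gives $\chi=0$. So $m$ is a norm.

**Abelian degrees.** Let $\iota:\operatorname{Jac}\Gamma\to A$ be the induced map. Let $\tau=\iota\iota^\dagger\in\operatorname{End}A$, where the adjoint refers to the principal polarization and to $N$. Up to sign, $\tau$ is the composite
$$A\xrightarrow{\phi_N}\operatorname{Pic}^0A\longrightarrow\operatorname{Jac}\Gamma\xrightarrow{\ \iota\ }A .$$
Its analytic representation is the Gram matrix $\big(\frac i2\int_\Gamma dz_j\wedge d\bar z_k\big)$, which is positive definite by transversality. Choose the $z_j$ so that this matrix is diagonal, with entries $\tau_1,\dots,\tau_g$. The characteristic polynomial of $\tau$ is $\prod(T-\tau_j)^2$, so the $\tau_j$ are independent of $v$.

Let $\langle\,,\rangle$ be the pairing on $A(\overline{\mathbb Q})\otimes\mathbb R$ with $\langle y,y\rangle=h_N(y)$. Let $u\ge0$ be a function on the spectrum of $\tau$. Then $u(\tau)$ is a symmetric element of $\operatorname{End}A\otimes\mathbb R$. It defines a symmetric real line bundle, which is nef with its canonical metric. We call it $\overline N_u$. It satisfies
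$$c_1(\overline N_u)=\frac i2\sum u(\tau_j)\,dz_j\wedge d\bar z_j,\qquad h_{\overline N_u}(y)=\langle u(\tau)y,y\rangle\le(\max u)\,h_N(y).$$

**Lemma 3.** *For $\chi\in\mathbb R^t$ and $\varphi$ of energy at most $E$,*
$$\mathbb E\,\Big|\int\varphi\,dd^c|\ell_\chi|-m(\chi)\nu(\varphi)\Big|^2\ll m(\chi)\,|\chi|\,\alpha E .$$

*Proof.* By homogeneity and continuity we may assume $0\ne\chi\in\mathbb Z^t$. Let $\overline D^\pm$ be the adelic divisors on $\Gamma$ with Green functions $\max(\pm\ell_\chi,0)$. Their sum $\overline D$ has degree $m=m(\chi)$, and $h_{\overline D}(x_i)\le|\chi|\alpha$. By (2), it suffices to prove $-\overline D^2\ll m|\chi|\alpha$.

Put $q=\sum\chi_jq_j$, and write $D^+-D^-=\sum n_P[P]$. This divisor represents the pullback of $\pm\phi_N(q)$, so
$$\sum n_P\,\pi(P)=\pm\tau q .$$
We have $\overline D^+\cdot\overline D^-\ge0$, because the supports are disjoint and the Green functions and curvatures are nonnegative. The canonical height of $\phi_N(q)$ is $2\langle q,\cdot\rangle$, and its curvature vanishes. Hence
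$$-\overline D^2\le\big|(\overline D^+-\overline D^-)^2\big|=2\langle q,\tau q\rangle .$$

Decompose $q$ into eigenvectors of $\tau$. Choose the component $q'$, with eigenvalue $\tau'$, for which $W=\tau'h_N(q')$ is largest. Then $-\overline D^2\le2gW$, and we may assume $W>0$.

Let $\overline B$ be the pullback of $\overline N_u$ to $\Gamma$, where $u$ is the indicator function of $\tau'$. Then $\deg B\le g\tau'$. The Green functions of $\overline D$ are nonnegative, so Cauchy–Schwarz gives
$$\overline D\cdot\overline B\ \ge\ \sum|n_P|\,h_{\overline B}(P)\ \ge\ h_{\overline N_u}(\tau q)/m\ =\ \tau'W/m .$$
Put $b=2gm/\tau'$. Then $(\overline D+b\overline B)^2\ge2gW$, while $\deg(D+bB)\ll m$. By (A1),
$$\frac Wm\ll|\chi|\alpha+\frac{m\beta}{\tau'}\le|\chi|\alpha+\beta\,h_N(q)\,\frac mW .$$
Therefore $W/m\ll|\chi|\alpha+(\beta h_N(q))^{1/2}\ll|\chi|\alpha$. ∎

**Lemma 4.** *Let $\tau_0>0$ and suppose $J=\{j:\tau_j\ge\tau_0\}$ is nonempty. Let $\varphi$ have energy at most $E$, with $|\varphi|\ll1$. Then the Hermitian matrix*
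$$S_{jk}=(\tau_j\tau_k)^{-1/2}\,\frac i2\int\varphi\,dz_j\wedge d\bar z_k\qquad(j,k\in J)$$
*satisfies $\mathbb E\,\|S-\nu(\varphi)I\|^2\ll(\beta E/\tau_0)^{1/2}$ in the Hilbert–Schmidt norm.*

*Proof.* Put $u(x)=1/x$ for $x\ge\tau_0$ and $u(x)=0$ otherwise. Let $\overline B$ be the pullback of $\overline N_u$ to $\Gamma$. It has degree $d=|J|$, and $h_{\overline B}(x_i)\le\beta/\tau_0$. By (A1) and (2),
$$0\le\overline B^2\ll\beta/\tau_0,\qquad \mathbb E\,|\operatorname{tr}S-d\,\nu(\varphi)|^2\ll\beta E/\tau_0 .$$
The last mean is also $O(1)$, so it is $\ll(\beta E/\tau_0)^{1/2}$. It remains to bound the trace-free part $S_0$ of $S$.

On $\Gamma\times\Gamma$, let $\overline L_\pm$ be the pullback of $\overline N_u$ under $(x,x')\mapsto\pi x\pm\pi x'$. Both are nef. By the parallelogram law, their mean is $\overline L_0=\mathrm{pr}_1^*\overline B+\mathrm{pr}_2^*\overline B$. Put
$$\overline L=\overline L_0+\overline L_+,\qquad\overline P=\overline L_+-\overline L_0,\qquad\overline D=\overline P+\tfrac1{2d}\overline L_0 .$$
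Then
$$c_1(\overline P)=\frac i2\sum_{j\in J}\tau_j^{-1}\,(dz_j\wedge d\bar z_j'+dz_j'\wedge d\bar z_j),\qquad c_1(\overline P)\wedge c_1(\overline L_0)=0.$$
For $\Phi(x,x')=\varphi(x)\varphi(x')$, expanding gives
$$\int\Phi\,c_1(\overline L)c_1(\overline P)=-2\operatorname{tr}(S^2),\qquad\int\Phi\,c_1(\overline L)c_1(\overline L_0)=4(\operatorname{tr}S)^2 .$$
Hence
$$\overline L\cdot\overline D\cdot\overline{\mathcal O}(\Phi)=-2\,\mathbb E\,\|S_0\|^2 .$$
The same computation with $\varphi=1$, for which $S=I$, gives $L\cdot D=0$. By (A3) and Cauchy–Schwarz,
$$4\big(\mathbb E\,\|S_0\|^2\big)^2\le\big|\overline L\cdot\overline D^2\big|\cdot\big|\overline L\cdot\overline{\mathcal O}(\Phi)^2\big| .$$

All triple products of $\overline L_+$ and $\overline L_-$ are nonnegative. So the first factor is $\ll\overline L_0^3=6d\,\overline B^2\ll\beta/\tau_0$. The second factor is $\mathbb E\int d\Phi\wedge d^c\Phi\wedge c_1(\overline L)$. It is $\ll E$, since $c_1(\overline L)\le3c_1(\overline L_0)$. ∎

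## 4. Equidistribution at small scales

By John's ellipsoid theorem, $m$ is comparable to a Euclidean norm. Diagonalize that norm by a real orthogonal change of the coordinates $w$. In the new coordinates,
$$m(\chi)\asymp\sum_j m_j|\chi_j|,\qquad m_j=m(e_j).$$
Fix a smooth $\vartheta:\mathbb R\to[0,1]$, equal to $1$ on $[-1,1]$ and supported in $(-2,2)$.

**Proposition 5.** *Let $r,r'>0$ satisfy $\epsilon:=\alpha/r+\beta/r'^2\le1$. For each $v$, let $f=f_v$ be a smooth real function on $G_1$ whose derivatives of order $0$ to $4$ in the coordinates $(z/r',\theta/r)$ are $O(1)$. Put $F_0=(f\circ p)\prod_j\vartheta(\ell_j/r)$. Then, for some $c>0$ depending only on $n$,*
$$\mathbb E\,|\nu(F_0)-\mu(f)|\ll\epsilon^{c}.$$

We index the $n$ coordinates $(z,w)$ by a single set and call them $y_j$. For $s>0$, define $r_j,\lambda_j,\epsilon_j$ as follows:
$$\begin{array}{llll}\text{toric }j:& r_j=r+sm_j,&\lambda_j=sm_j/r_j,&\epsilon_j=\alpha/r_j;\\ \text{abelian }j:& r_j^2=r'^2+s\tau_j,&\lambda_j=s\tau_j/r_j^2,&\epsilon_j=\beta/r_j^2.\end{array}$$
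Put $\kappa=\max_j\lambda_j\epsilon_j$. Then $\kappa\le\epsilon\max_j\lambda_j(1-\lambda_j)$. Each $\lambda_j$ has the form $s/(s+s_j)$ with $s_j>0$. Hence, for every $c>0$,
$$\int_0^\infty\kappa^c\,\frac{ds}s\ll_c\epsilon^c. \tag{3}$$
This bound does not depend on the degrees of the curve, which is why no logarithm is lost.

For fixed $s$, *rescale* by replacing each $y_j$ with $y_j/r_j$. In the rescaled coordinates put $U_a=\{\max_j|\ell_j|\le a\}$. The *tangential coordinates of index $j$* are $\operatorname{Re}z_j,\operatorname{Im}z_j$ if $j$ is abelian, and $\theta_j$ if $j$ is toric.

**Lemma 6.** *Fix $s$ and rescale. Let $F=(F_v)$ be smooth real functions on $G(\mathbb C)$, supported in $U_2$, whose derivatives of order $0$ to $3$ are $O(1)$. For every tangential coordinate $\xi$ of index $j$,*
$$\lambda_j\,\mathbb E\,|\nu(\partial_\xi F)|\ll\kappa^c$$
*with $c>0$ depending only on $n$.*

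*Proof.* Write $X\approx Y$ if $\mathbb E|X-Y|\ll\kappa^c$ for some $c>0$ depending only on $n$. By Jensen's inequality, $X\approx0$ implies $|X|^{1/2}\approx0$. For a $1$-form $\omega$ on $\Gamma^\circ$, let $\|\omega\|^2$ be $s$ times its squared $L^2$-norm over $U_2$.

Call $j$ *active* if $\lambda_j\ge\kappa^{1/4}$. The assertion is trivial for inactive $j$. For active $j$ we have $\epsilon_j\le\kappa^{3/4}$ and $\epsilon_j/\lambda_j\le\kappa^{1/2}$. Let $\ell'$ and $u'_P$ be the vectors of active components of the rescaled $\ell$ and $u_P$.

*Step 1: areas.* For abelian $j$ we have $s\,\frac i2\int dz_j\wedge d\bar z_j=\lambda_j$. For toric $j$, the residue theorem shows that $s\,d^c\ell_j$ has integral $\lambda_j/2$ along almost every level set of $\ell_j$. Therefore
$$s\int_{|\ell_j|\le a}d\ell_j\wedge d^c\ell_j=a\lambda_j. \tag{4}$$
So $\|dy_j\|\ll1$ for all $j$, and $\|dy_j\|\approx0$ for inactive $j$.

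Call a smooth function $\varphi$ on $G(\mathbb C)$ *admissible* if it is supported in $U_3$ and its derivatives of order $0$ to $2$ are $O(1)$. By the same area bounds, its real and imaginary parts have energy $O(1/s)$, and $s\int|dd^c\varphi|\ll1$.

*Step 2: the arithmetic input.* Let $\varphi$ be admissible. Apply Lemma 4 to the set of active abelian indices, noting that $\beta/(s\tau_j)=\epsilon_j/\lambda_j$. For such indices $j,k$ we get
$$\mathbb E\,\Big|s\,\frac i2\int\varphi\,dz_j\wedge d\bar z_k-\delta_{jk}\lambda_j\nu(\varphi)\Big|\ll\kappa^{1/8}. \tag{5}$$
For $\psi(x)=|\chi\cdot x|$ with $|\chi|=1$, Lemma 3 gives
$$\mathbb E\,\Big|s\int\varphi\,dd^c\psi(\ell')-s\sum_P\psi(u_P')\,\nu(\varphi)\Big|\ll\kappa^{1/8}. \tag{6}$$

Integrate $|\chi\cdot x|$ against the standard Gaussian measure in $\chi$, with weight $1$ or $\chi_j\chi_k-\delta_{jk}$. The results are $\sqrt{2/\pi}$ times $|x|$ and $x_jx_k/|x|$, respectively. Thus (6) also holds for $\psi(x)=|x|$ and for $\psi_{jk}(x)=x_jx_k/|x|$, where $\psi_{jk}(0)=0$.

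*Step 3: two small norms.* Put
$$\eta=\kappa^{1/32},\qquad\rho=(\eta^2+|\ell'|^2)^{1/2},\qquad\phi_j=\ell_j/\rho\quad(j\text{ active toric}).$$
Choose an admissible cutoff $\Theta\ge0$ equal to $1$ on $U_2$. By (1), $\mathbb E\,\nu(\Theta|\ell'|^2)\ll\kappa^{3/4}$. Applying (5) to $\Theta|\ell'|^2$ gives
$$\eta^{-1}\big\|\,|\ell'|\,dz_k\big\|\approx0\qquad(k\text{ active abelian}). \tag{7}$$

We have $|\rho-|\ell'||\le\eta$. Integration by parts and (6) therefore give
$$s\int\Theta\,dd^c\rho\ll1,\qquad\mathbb E\ s\int\Theta|\ell'|^2\,dd^c\rho\ll\eta .$$
Also $dd^c\rho\ge0$ and $\rho\le2\eta^{1/2}+\eta^{-1/2}|\ell'|^2$. Hence $s\int_{U_2}\rho\,dd^c\rho\approx0$.

As a function of $\ell'$, the function $\rho$ has gradient $(\phi_j)$ and Hessian between $0$ and $\rho^{-1}I$. Since $\ell'$ is harmonic, it follows that $\sum_jd\phi_j\wedge d^c\phi_j\le\rho^{-1}dd^c\rho$. Thus
$$\|\rho\,d\phi_j\|\approx0. \tag{8}$$

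*Step 4: active abelian $j$.* Stokes' formula gives
$$0=s\int dF\wedge d\bar z_j=\sum_ks\int\frac{\partial F}{\partial y_k}\,dy_k\wedge d\bar z_j .$$
The terms with $k$ inactive are $\approx0$ by Cauchy–Schwarz.

For $k$ active toric, split the domain and apply Cauchy–Schwarz on each part. The part $|\ell_k|\le\eta$ contributes $O(\eta^{1/2})$ by (4). The rest contributes $O(\eta^{-1}\|\,|\ell'|\,dz_j\|)$, which is $\approx0$ by (7).

Applying (5) to the remaining terms gives $\lambda_j\nu(\partial F/\partial z_j)\approx0$. Since $F$ is real, this covers both tangential coordinates.

*Step 5: active toric $j$.* Let $\xi$ run over all $2n$ real coordinates, and write $F_\xi=\partial_\xi F$. These functions are admissible. Stokes' formula gives
$$0=s\int d\phi_j\wedge dF=\sum_\xi s\int F_\xi\,d\phi_j\wedge d\xi .$$
There are three kinds of terms.

* Suppose $\xi$ has abelian or inactive index. Integration by parts bounds the term by $O(\|dF_\xi\|\,\|\phi_j\,d\xi\|)$. This is $\approx0$ by Step 1 and (7), since $|\phi_j|\le\min(1,|\ell'|/\eta)$.
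* Suppose $\xi=\ell_k$ with $k$ active. Then $d\phi_j\wedge d\ell_k=-d(\ell_k\,d\phi_j)$. The term is $\approx0$ by integration by parts and (8).
* Suppose $\xi=\theta_k$ with $k$ active. Then $d\theta_k=2\pi\,d^c\ell_k$, and
$$d\phi_j\wedge d^c\ell_k=dd^c(\phi_j\ell_k)-d(\ell_k\,d^c\phi_j).$$
The second summand contributes $\approx0$ by (8). In the first we may replace $\phi_j\ell_k$ by $\psi_{jk}(\ell')$, since they differ by at most $\eta$.

By (6), the vector $\mathbf v=(\nu(F_{\theta_k}))_{k\text{ active}}$ therefore satisfies $T\mathbf v\approx0$, where $T_{jk}=s\sum_P\psi_{jk}(u_P')$. We have $|\mathbf v|\ll1$ and $s\sum_P|u_P'|\ll1$. Cauchy–Schwarz now gives
$$\Big(\sum_k\lambda_k|\mathbf v_k|\Big)^2\ll\Big(s\sum_P|\mathbf v\cdot u_P'|\Big)^2\ll\mathbf v\cdot T\mathbf v\approx0 .$$
This proves the lemma. ∎

*Proof of Proposition 5.* Start in the unscaled coordinates. Let $\mathcal G_s$ be the centred Gaussian measure on $\operatorname{Lie}G_1$ with variance $r_j(s)^2-r_j(0)^2$ in each tangential coordinate of index $j$. Put
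$$F_s=\big((f*\mathcal G_s)\circ p\big)\prod_{j\text{ toric}}\vartheta\big(\ell_j/r_j(s)\big).$$
All $m_j$ and $\tau_j$ are positive. Hence $\nu(F_s)\to\mu(f)$ as $s\to\infty$. Also $\nu(F_s)\to\nu(F_0)$ as $s\to0$.

In the coordinates rescaled at time $s$, the derivatives of $F_s$ of order at most $4$ are $O(1)$. To see this, let a tangential derivative of index $j$ fall on $f$ if $r_j(s)\le2r_j(0)$, and on the Gaussian otherwise.

The heat equation gives, with the right side written in rescaled coordinates,
$$s\,\partial_sF_s=\sum_{j\text{ abelian}}\frac{\lambda_j}2\big(\partial_{\operatorname{Re}z_j}^2+\partial_{\operatorname{Im}z_j}^2\big)F_s+\sum_{j\text{ toric}}\lambda_j\big(\partial_{\theta_j}^2-\ell_j\partial_{\ell_j}\big)F_s .$$
Lemma 6, applied to the first derivatives of $F_s$, bounds the second-order terms. By (1), each remaining term contributes $\ll\lambda_j\epsilon_j\le\kappa$. Thus $\mathbb E\,|s\,\partial_s\nu(F_s)|\ll\kappa^c$. Integrate and use (3). ∎

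## 5. Proof of Theorem 2

**Lemma 7.** *Let $X$ be transverse, and let $\alpha,\beta>0$ satisfy $\gamma\sqrt\beta\le\alpha$. Suppose that the points with $h_M\le\alpha$ and $h_N\le\beta$ are dense in $X$. Then $X$ contains a transverse curve with infinitely many points satisfying $h_M\ll\alpha$ and $h_N\ll\beta$.*

*Proof.* We may assume $d=\dim X\ge2$ and $\alpha,\beta\in\mathbb Q$. On $\overline G$, the $j$-th summand of $h_M$ is nonnegative off the two corresponding boundary divisors. On them it equals $\pm2\langle q_j,\pi(\cdot)\rangle$ by (A4). So $h_M\ge-2t\gamma h_N^{1/2}$ everywhere. Therefore the semipositive bundle
$$\overline L=\overline M/\alpha+\overline N/\beta+\overline{\mathcal O}(t^2+1)$$
has height at least $1$ at every point. By (A1), $\overline L^{d+1}\cdot\overline X\ll L^d\cdot\overline X$.

For large divisible $m$, (A1) provides a basis of $H^0(\overline G,mL)$ of norm at most $1$ at every place. Consider its linear combinations with roots of unity as coefficients. They are Zariski dense in the space of sections. Their norms are at most $1$ at finite places and, for large $m$, at most $e^m$ at infinite places. By the induction formula for heights, cutting a variety $Y$ properly by such a section raises
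$$(\overline L^{\dim Y+1}\cdot Y)\big/(L^{\dim Y}\cdot Y)$$
by at most $1$.

By Bertini's theorem, $d-1$ general sections cut $\overline X$ in an integral curve. The condition that its tangent lines span $\operatorname{Lie}G$ is open. It is nonempty for large $m$, because the tangent spaces of $X$ span $\operatorname{Lie}G$ and we can prescribe tangent lines at $n$ distinct smooth points.

We thus obtain a transverse curve $Y\subset\overline X$ with $\overline L^2\cdot Y\ll L\cdot Y$. By (A1), infinitely many points of $Y\cap G$ have $h_{\overline L}\ll1$. ∎

**Lemma 8.** *Let $Z,a,b$ be as in Theorem 2, and fix an archimedean place. For $c_1>0$ put $r=c_1/a$ and $r'^2=c_1/b$. Give $G(\mathbb C)$ the Euclidean metric with coordinates $(z/r',w/r)$, and put $R_0=2+2\sqrt t$. Then the points of $G_1$ within distance $R_0$ of $Z$ have $\mu$-measure $O(c_1)$.*

*Proof.* Use the coordinates of §2. Fix a smooth convex function $\psi$ with $\psi''>0$ on $[-R_0-1,R_0+1]$ and $\psi(x)=|x|$ for large $|x|$. The form
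$$\Omega=c_1(\overline N)/r'^2+\sum_jdd^c\psi(\ell_j/r)$$
extends to a smooth semipositive form on $\overline G$ in the class $(aM+bN)/c_1$.

On the collar $V=\{|\ell|\le(R_0+1)r\}$, the form $\Omega$ dominates a constant multiple of the Euclidean Kähler form. Also, $\Omega^n$ has bounded density and is supported in a collar of bounded width. Since $aM+bN-Z$ is nef,
$$\operatorname{vol}_{2n-2}(Z\cap V)\ll\int_Z\Omega^{n-1}\le c_1\int_{\overline G}\Omega^n\ll c_1\operatorname{vol}(G_1).$$

Suppose $y\in G_1$ is within distance $R_0$ of $Z$. By Lelong's inequality, the lift of $Z$ to the universal cover has volume $\gg1$ in the ball of radius $R_0+1$ about a lift of $y$. By Fubini's theorem, the integral of this local volume over all $y\in G_1$ is $\ll\operatorname{vol}_{2n-2}(Z\cap V)$. The lemma follows. ∎

*Proof of Theorem 2.* Suppose that the points in question are dense, for a constant $c_0$ in place of $c(n)$. Put
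$$\alpha=c_0/a,\qquad\beta=\min(c_0/b,\ \alpha^2/\gamma^2),$$
omitting the second entry if $\gamma=0$. By Lemma 7, after multiplying $\alpha$ and $\beta$ by a constant, §§3–4 apply to a curve contained in $Z$.

Fix $c_1=c_1(n)$ so that the set in Lemma 8 has measure at most $1/2$. At each place, take the indicator function of its complement in $G_1$. Convolve it with a fixed smooth probability density supported in the unit ball of $\operatorname{Lie}G_1$, and call the result $f$.

Then $f$ satisfies the derivative bounds of Proposition 5, and $\mu(f)\ge1/2$. The support of $F_0$ misses $Z$, so $\nu(F_0)=0$. But $\epsilon\ll c_0/c_1$. For $c_0$ small in terms of $n$, this contradicts Proposition 5. ∎

## 6. Small points on a hypersurface

From now on, constants may depend on $G$, $N$ and $K$. We turn Theorem 2 into a statement about individual points.

**Proposition 9.** *There are $c,C>0$ with the following property. Let $k\ge2$ be an integer, and let $Z$ be an effective divisor with $kM+k^2N-Z$ nef. Then the points of $Z\cap G$ with $H\le c/k$ lie in a union of proper cosets of total degree at most $k^C$.*

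We need a lemma about the Weil height $h$.

**Lemma 10.** *Let $Y\subset\mathbb P^e$ be irreducible of dimension $d\ge1$ and degree $\Delta$. Let $S\subset Y(\overline{\mathbb Q})$ consist of points of height at most $B$. Suppose that every form of degree at most $2(d+1)\Delta$ vanishing on $S$ vanishes on $Y$. Then $Y$ has a dense set of points of height $O_{e,B}(1)$.*

*Proof.* Choose linear forms $u_0,\dots,u_d$ with roots of unity as coefficients and no common zero on $Y$. They define a finite map $u:Y\to\mathbb P^d$ of degree $\Delta$.

For each coordinate $X_j$, the image of $Y$ under $(u_0:\dots:u_d:X_j)$ is a hypersurface. Its equation $P_j$ can be taken monic in the last variable, and its degree $\Delta_j$ divides $\Delta$.

Consider the forms of degree $T=2(d+1)\Delta_j$ on $\mathbb P^{d+1}$, a space of dimension $R$ say. Those vanishing on the image of $S$ are exactly the multiples of $P_j$. They form a subspace of dimension at least $R/2$. It is cut out by at most $R/2$ evaluation conditions, each of height $O(T)$, so its height is $O(RT)$.

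The absolute Siegel lemma [DP1, Lemme 4.7] says that a subspace $V$ contains a nonzero vector of height at most $h(V)/\dim V+\frac12\log\dim V+1$. So some nonzero multiple of $P_j$ has height $O(T)$. By Gelfond's inequality, $h(P_j)\ll\Delta_j$.

Let $\zeta$ be a tuple of $d+1$ roots of unity whose fibre under $u$ has $\Delta$ distinct points $y$. Normalize their coordinates by $u(y)=\zeta$. Then
$$\prod_y\big(U-X_j(y)\big)=P_j(\zeta,U)^{\Delta/\Delta_j}.$$
Hence $\sum_yh(X_j(y))\ll\Delta$ for each $j$, and some $y$ in the fibre has height $O(1)$. These points have dense image in $\mathbb P^d$, so they are dense in $Y$. ∎

*Proof of Proposition 9.* Put $m=C_1k$ for a large integer $C_1$. Let $S$ be the set of points of $Z\cap G$ with $H\le1/m$. Let $X\subset Z\cap G$ be irreducible.

Suppose $X$ is transverse. Let $Y$ be the closure of $[m]X$, so that $\deg Y\le m^{2n}\deg X$. The points of $[m](S\cap X)$ have $H\le1$, hence bounded Weil height. If they satisfied the hypothesis of Lemma 10, then $X$ would have a dense set of points with $H\ll1/m$. For large $C_1$ this contradicts Theorem 2 with $a=k$ and $b=k^2$.

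So some form of degree $O(\deg Y)$ vanishes on $[m](S\cap X)$ but not on $Y$. Pull it back by $[m]$ and apply Bézout's theorem. We find that $S\cap X$ lies in a proper closed subset of $X$ of total degree at most $(k\deg X)^{O(1)}$.

Suppose instead that $X$ is not transverse. The smallest coset containing $X$ is then proper. It is the closure of the image of $X^{2n+1}$ under the fixed morphism
$$(x_0,\dots,x_{2n})\longmapsto x_0+\sum_{j=1}^n(x_{2j-1}-x_{2j}).$$
So its degree is $O((\deg X)^{2n+1})$.

Start with the components of $Z\cap G$, which have total degree $O(k^2)$, and apply these two cases repeatedly. Points are not transverse, so the process ends after at most $n$ rounds. ∎

## 7. Proof of Theorem 1

We may assume $\sqrt{-1}\in K$. Indeed, a $K$-orbit splits into at most two orbits over $K(\sqrt{-1})$, and $D$ drops by a factor at most $2$. Let $v_0$ be the given complex place.

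The construction of small bases by iteration follows ideas of Baker and Looper, as used in [Y].

**Lemma 11.** *There are bundles $L_i=a_iM+b_iN$ for $i\ge1$, with $a_i\asymp2^i$ and $b_i\asymp4^i$, such that $H^0(\overline G,L_i)$ has a $K$-basis with sup-norms at most $C_v^{\,i}$ at each place $v$. Here $C_v\ge1$, and $C_v=1$ for almost all $v$.*

*Proof.* The map $\Phi=[2]$ is finite on $\overline G$, with $\Phi^*\overline M=2\overline M$ and $\Phi^*\overline N=4\overline N$. Choose a multiple $L_0$ of $M+N$ so large that $\Phi_*L_0$ is globally generated. Let $\mathcal K$ be the kernel of $H^0(L_0)\otimes\mathcal O\to\Phi_*L_0$.

By Fujita's vanishing theorem, some multiple $L_1$ of $M+N$ satisfies $H^1(\mathcal K\otimes L_1\otimes P)=0$ for every nef $P$. Put $L_{i+1}=L_0+\Phi^*L_i$ for $i\ge1$. Each $L_i-L_1$ is nef. Hence the products $s\cdot\Phi^*s'$, with $s\in H^0(L_0)$ and $s'\in H^0(L_i)$, span $H^0(L_{i+1})$. The lemma follows by induction. ∎

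Fix $k=2^i\ge4$, and write $L=L_i=aM+bN$. The direct image of $L$ on $A$ is a sum of $(2a+1)^t$ line bundles algebraically equivalent to $bN$. So
$$R:=h^0(L)=(2a+1)^t\,b^g\,N^g/g!.$$
For a real function $F$ on $G_1$, put $\|s\|_F^2=\int\|s\|^2e^{-2F}d\mu$.

**Lemma 12.** *Let $\delta\ge2$ be an integer, let $\Lambda\ge1$, and suppose $\zeta:=\Lambda(\delta/k)^{2\sigma_0}\le1$. If $\|\nabla^jF\|_\infty\le\Lambda\delta^j$ for $j=0,1,2$, then for every $y\in G_1$ and every section $s$ of $L$,*
$$\|s(y)\|^2e^{-2F(y)}\le(1+O(\zeta))\,R\,\|s\|_F^2 .$$

*Proof.* Use coordinates $(z,\theta)$ on $G_1$ centred at $y$, with $z$ in a fixed small ball and $\theta\in(\mathbb R/2\pi\mathbb Z)^t$. There
$$\|s\|^2=|u(z,\theta)|^2e^{-\pi b|z|^2},\qquad d\mu=\frac{g!}{N^g}\,dz\,\frac{d\theta}{(2\pi)^t},$$
where $dz$ is Lebesgue measure. The function $u$ is holomorphic in $z$ and is a trigonometric polynomial of degree at most $a$ in each $\theta_j$.

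Let $\xi(z)$ be the complex linear form whose real part is the $z$-differential of $F$ at $y$. For a large constant $C$, put
$$p_j(\theta)=\frac{\partial_{\theta_j}F(y)}{\Lambda\delta}\,\sin\delta\theta+C\Big(1-\frac{\sin^2(\delta\theta/2)}{\delta^2\sin^2(\theta/2)}\Big).$$
This is a bounded trigonometric polynomial of degree at most $\delta$, vanishing at $0$. The expression in the large parentheses is $\gg\min(1,\delta^2\theta^2)$ on $[-\pi,\pi]$. Use Taylor's formula when $\delta|\theta|\le1$, and the bounds on $F$ and $\nabla F$ otherwise. This gives
$$F(z,\theta)\le F(y)+\operatorname{Re}\xi(z)+C\Lambda\delta^2|z|^2+\Lambda\sum_jp_j(\theta_j).$$

Choose an integer $m\asymp\Lambda$ with $m\ge\Lambda\sup|p_j|$ for all $j$. Put $g_j=(1-\Lambda p_j/m)^m$. Then $g_j(0)=1$ and $0\le g_j\le e^{-\Lambda p_j}$.

The function $\tilde u=u\,e^{-\xi}\prod_jg_j(\theta_j)$ is holomorphic in $z$ and has degree at most $a+m\delta$ in each $\theta_j$. Put $b'=b+2C\Lambda\delta^2/\pi$. The submean inequality in $z$ and Cauchy–Schwarz in $\theta$ give
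$$e^{2F(y)}\|s\|_F^2\ \ge\ \int|\tilde u|^2e^{-\pi b'|z|^2}d\mu\ \ge\ \frac{g!}{N^g}\cdot\frac{\|s(y)\|^2}{(2a+2m\delta+1)^t\,b'^{\,g}\,(1+O(1/b))} .$$
Since $a\asymp k$ and $b\asymp k^2$, the lemma follows. ∎

**Proposition 13.** *Suppose that $H(x)\le1/k$ and that no nonzero section of $L$ over $K$ vanishes at $x$. Let $\delta\ge2$ be an integer, and let $f$ be a smooth real function on $G_1$ with $\|\nabla^jf\|_\infty\le\delta^j$ for $j=0,1,2$. Then*
$$|\mu_x(f\circ p)-\mu(f)|\ll(\log k)^{1/2}(\delta/k)^{\sigma_0}.$$

*Proof.* Call the right side $\zeta$. We may assume $\zeta\le1$. Put $\Lambda=(\log k)/\zeta$ and $F=\pm\Lambda f$. Then $\zeta=\Lambda(\delta/k)^{2\sigma_0}$, so Lemma 12 applies to $uF$ for $0\le u\le1$.

Let $\mathcal D(u)$ be the Gram determinant, for $\|\cdot\|_{uF}$, of the basis in Lemma 11. Put $\mathcal B_u=\sum\|s_j\|^2e^{-2uF}$, summed over an orthonormal basis for this norm. Differentiating the determinant, as in [BB], gives
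$$\frac{d}{du}\log\mathcal D(u)=-2\int F\,\mathcal B_u\,d\mu .$$
We have $\mu(\mathcal B_u)=R$, and $\mathcal B_u\le(1+O(\zeta))R$ by Lemma 12. So $\mu(|\mathcal B_u-R|)\ll\zeta R$. Since $\mathcal D(0)\le k^{O(R)}$ and $\Lambda\zeta=\log k$,
$$\frac1{2R}\log\mathcal D(1)\le-\mu(F)+O(\log k).$$

Apply Minkowski's theorem to the $\mathcal O_K$-span of the basis. Use a ball for $\|\cdot\|_F$ at $v_0$, and the unit ball in the coefficients at the other infinite places. Since $\log R\ll\log k$, we obtain a nonzero section $s$ over $K$ with
$$\log\|s\|_F\le-\mu(F)+O(\log k).$$
Its sup-norms are at most $R\,C_v^{\,i}$ at the other infinite places and at most $C_v^{\,i}$ at the finite places. By Lemma 12,
$$\log\|s\|\le F-\mu(F)+O(\log k)\quad\text{on }G_1 .$$

Now let $y\in G(\mathbb C)$. Its fibre in $\overline G$ is a union of $2^t$ closed polydiscs, indexed by the signs of the $\ell_j$. Inside each, $\log\|s\|$ is the logarithm of the modulus of a polynomial. So it is at most the Poisson integral of its values on the compact torus.

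The Poisson kernel of radius $e^{-|\ell_j|}$ is even and is $O(|\ell_j|/\theta^2)$. The symmetric second differences of $F$ are $O(\Lambda\min(1,\delta^2\theta^2))$. Integrating in one variable at a time gives
$$\log\|s(y)\|\le F(p(y))-\mu(F)+O\big(\log k+\Lambda\delta|\ell(y)|\big).$$
The last term is absent if $t=0$. If $t>0$, its $\mu_x$-mean is $O(1)$, because $\Lambda\delta\le k$ and $\mu_x(|\ell|)\ll h_M(x)\le1/k$.

Finally, $s(x)\ne0$ and $h_{\overline L}(x)=ah_M(x)+bh_N(x)\ll1$. Computing this height with $s$, and using the bounds at the other places, gives $\mu_x(\log\|s\|)\ge-O(\log k)$. Therefore
$$\mu(F)-\mu_x(F\circ p)\le O(\log k).$$
Divide by $\Lambda$ and use both signs. ∎

*Proof of Theorem 1.* Suppose first that $H(x)\le c_2/k$ for a small constant $c_2<1$, and that a nonzero section of $L$ over $K$ vanishes at $x$. Apply Proposition 9 with a fixed multiple of $k$. The whole orbit of $x$ then lies in a union $W$ of proper cosets of total degree $k^{O(1)}$.

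The intersection of all $K$-conjugates of $W$ contains $x$ and is cut out by forms of degree at most $\deg W$. By Bézout's theorem it has total degree $k^{O(1)}$. Its components are proper cosets, and the Galois group permutes them. Hence $D(x)\le k^{C_2}$ for a constant $C_2$.

Take $c=1/C_2$ in the definition of $\varepsilon$. Since $\operatorname{dist}(y,p(y))\ll|\ell(y)|$, concavity gives
$$|\mu_x(f)-\mu_x(f\circ p)|\ll h_M(x)^\sigma .$$
So it suffices to treat $f\circ p$. We may assume $\mu(f)=0$, and then $|f|\ll1$ on $G_1$. The theorem is now trivial if $\varepsilon>c_2/4$.

Otherwise, let $k=2^i$ be the largest power of two not exceeding $c_2/\varepsilon$. Then $H(x)\le c_2/k$ and $D(x)>k^{C_2}$. By the first two paragraphs, no nonzero section of $L$ over $K$ vanishes at $x$. So Proposition 13 applies.

Mollify $f|_{G_1}$ at the scales $2^{-j}$ and take successive differences. This gives
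$$f=\sum_{j=1}^if_j+O(k^{-\sigma}),\qquad\|\nabla^lf_j\|_\infty\ll2^{j(l-\sigma)}\quad(l=0,1,2).$$
By Proposition 13,
$$|\mu_x(f\circ p)-\mu(f)|\ll k^{-\sigma}+(\log k)^{1/2}\sum_{j=1}^i2^{-j\sigma}(2^j/k)^{\sigma_0}\ll k^{-\min(\sigma,\sigma_0)}(\log k)^{3/2}.$$
Since $k\asymp1/\varepsilon$, the theorem follows. ∎

## 8. Strict sequences and optimality

**Lemma 14.** *If $H(x_i)$ and $D(x_i)$ are bounded, then a subsequence lies in a single proper coset. If moreover $H(x_i)\to0$, this coset lies in a proper algebraic subgroup.*

*Proof.* Translations extend to $\overline G$ and preserve degrees. Over $\mathbb C$, the connected subgroups of bounded degree form a countable constructible subset of a Chow variety, so they are finite in number.

We may therefore assume that the cosets computing $D(x_i)$ are translates of one subgroup $B$. The images of the $x_i$ in $G/B$ have bounded degree. They also have height $O(H(x_i))$, by the comparison of canonical heights under homomorphisms [K]. By Northcott's theorem they are constant along a subsequence. If $H(x_i)\to0$, this constant has height zero and is torsion. ∎

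Recall that a sequence is strict if no subsequence lies in a proper algebraic subgroup. By Lemma 14, $D(x_i)\to\infty$ along every strict small sequence. Theorem 1 thus gives $\mu_{x_i}\to\mu$, which is Kühne's theorem at the given place.

**Proposition 15.** *For every $0<\sigma\le1$ and every integer $m\ge1$, there are a function $f$ as in Theorem 1 and points $x_i$ such that*
$$D(x_i)\to\infty,\qquad H(x_i)\ll1/m,\qquad|\mu_{x_i}(f)-\mu(f)|\gg m^{-\sigma}.$$

*Proof.* Choose a finite $K$-morphism $u:\overline G\to\mathbb P^n$ with $u(0)=(1:0:\dots:0)$. Lift a generic sequence of torsion points of $\mathbb G_m^n\subset\mathbb P^n$ to a generic sequence $y_i$ in $G$. The $y_i$ have bounded height, and all their conjugates avoid a fixed neighbourhood of $0$.

Let $f_0\ge0$ be a smooth function with compact support in this neighbourhood and $\mu(f_0)>0$. Choose $x_i$ with $mx_i=y_i$. Then $H(x_i)\ll1/m$. The sequence $(x_i)$ is generic, so $D(x_i)\to\infty$ by Lemma 14.

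The function $m^{-\sigma}f_0\circ[m]$ has $\sigma$-Hölder constant $O(1)$. It vanishes on the orbit of each $x_i$, and its integral is $m^{-\sigma}\mu(f_0)$. A constant multiple of it is the required $f$. ∎

Hence the exponent of $H(x)$ in Theorem 1 cannot be increased when $\sigma\le\sigma_0$.
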